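\documentclass[11pt]{article}
\usepackage{times}
\usepackage{fullpage}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[ruled,vlined]{algorithm2e}

\newcommand\asgn{\leftarrow}
\newcommand\tO{{\widetilde O}\/}
\newcommand\T{\mathbb{T}}
\newcommand\Ex{\mathbb{E}}
\newcommand\pE{\widetilde{\mathbb{E}}}
\newcommand\val{\textnormal{val}}
\newcommand\dist{\textnormal{dist}}
\newcommand\Inf{\textnormal{Inf}}
\newcommand\hub{\textnormal{hub}}
\newcommand\eps{\varepsilon}
\newcommand\req[1]{(\ref{#1})}

\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}

\newcommand{\qed}{\hbox{\rule{6pt}{6pt}}}
\newenvironment{proof}[1][]{\paragraph{Proof{#1}}}{\hfill\qed\medskip\par}
\newcommand\packlist{\setlength{\itemsep}{1pt}
\setlength{\parskip}{0pt}\setlength{\parsep}{0pt}}

\begin{document}
\setcounter{page}0

\title{Nearly exponential hardness of coloring 3-colorable graphs}
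\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\thispagestyle{empty}

\begin{abstract}
We study how much time it takes to color a 3-colorable graph with a constant number of colors. This was recently shown to be NP-hard for every constant. The reductions have size $N^c$, where $c$ grows with the number of colors, so they leave room for a $2^{n^{\eps}}$-time algorithm of the kind known for unique games.

We show that no such algorithm exists unless 3SAT has one. For every $\delta>0$, we give a linear-size reduction from Label Cover to bounded-degree graphs that are either 3-colorable or have no independent set of size $\delta n$. Combined with a known PCP, it maps a 3SAT formula of size $N$ to a graph with $\tO(N)$ vertices. Thus coloring with any constant number of colors takes time $2^{n^{1-o(1)}}$ if 3SAT takes time $2^{N^{1-o(1)}}$. The reduction also shows, with no assumption, that the Lasserre hierarchy needs $\Omega(n)$ levels to tell chromatic number $3$ from any larger constant, and that it is NP-hard to color 3-colorable graphs with a number of colors that tends to infinity.
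\end{abstract}

\newpage
\section{Introduction}
We are given a graph on $n$ vertices with the promise that it is 3-colorable, and we want to color it with few colors. In polynomial time, Wigderson \cite{Wig83} used $O(n^{1/2})$ colors and Blum \cite{Blum94} used $\tO(n^{3/8})$. Karger, Motwani, and Sudan \cite{KMS98} introduced semi-definite programming (SDP) and reached $\tO(n^{1/4})$. Better SDP rounding \cite{ACC06,Chl07} and better combinatorial algorithms \cite{KT17} then led to the bound $\tO(n^{0.19747})$ of Kawarabayashi, Thorup, and Yoneda \cite{KTY24}. In 2026 the SDP side was improved several times \cite{BHL26,NT26,MM26,Ana26}, most recently to $O(n^{0.1537})$ colors by Deguchi, Kawarabayashi, Yoneda, and Yoneda \cite{DKYY26}.

As for hardness, four colors were ruled out by Khanna, Linial, and Safra \cite{KLS00} and five by Barto, Bul\'{\i}n, Krokhin, and Opr\v{s}al \cite{BBKO21}. Hardness for every constant was first derived from variants of the Unique Games Conjecture \cite{DMR09,GS20}. It became a theorem in 2026, in two ways. Fei, Minzer, and Wang \cite{FMW26} proved the 4-to-1 Games Conjecture, which implies it by \cite{GS20}. OpenAI \cite{OAI26} gave a direct reduction from Label Cover, which shows that it is NP-hard even to find an independent set of size $\delta n$.

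There are also unconditional lower bounds for specific algorithms. Several hierarchies based on local consistency and linear equations are known to fail for every constant number of colors \cite{CZ22,CGP25}. The algorithms above use the Lasserre hierarchy, and the lack of integrality gaps for it is pointed out in \cite{KTY24}.

\subsection{Interplay between time and colors and our main result}

NP-hardness does not say how much time is needed. With $Q$ colors, we can split the vertices into $\lfloor Q/3\rfloor$ parts and 3-color each by brute force, in time $2^{O(n/Q)}$. The question is whether extra colors can buy much more than this. Could $Q$ colors be had in time $2^{n^{\eps}}$, with $\eps\to0$ as $Q\to\infty$?

\paragraph{Subexponential algorithms}
For closely related problems the answer is yes. Arora, Barak, and Steurer \cite{ABS15} gave such an algorithm for unique games, and Steurer \cite{Ste10} gave one for $d$-to-1 games. Arora and Ge \cite{AG11} brought the underlying spectral methods to coloring. Because of Steurer's algorithm, we cannot expect a negative answer from a reduction that passes through $d$-to-1 games of small soundness, as the one in \cite{FMW26} does.

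\paragraph{The size of the direct reduction}
The reduction in \cite{OAI26} avoids $d$-to-1 games, but it forms tuples of $r-1$ independent Label Cover tests. From $M$ tests it produces $\Theta(M^{r-1})$ vertices, where $r$ comes from Ramsey's theorem and grows as $\delta$ shrinks. Even if 3SAT takes nearly exponential time, this excludes only time $2^{n^{c(\delta)}}$ with $c(\delta)\to0$.

\paragraph{Our result}
We give a reduction of linear size. Label Cover is defined in Section~\ref{sec:prelim}. We write $G\to C_g$ if $G$ has a homomorphism to the cycle of length $g$. For odd $g$ this implies that $G$ is 3-colorable, and for $g=3$ the two are the same.

\begin{theorem}\label{thm:main}
For every $\delta>0$ and odd $g\geq3$, there is a $\sigma>0$ with the following property. For every $K$ there is a constant $C$ and a polynomial-time algorithm that maps a Label Cover instance $\Psi$ with $M$ tests and alphabets of size at most $K$ to a graph $G$ with $n\leq CM$ vertices and maximum degree at most $C$, such that
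\begin{itemize}\packlist
\item if $\val(\Psi)=1$, then $G\to C_g$;
\item if $\val(\Psi)\leq\sigma$, then every independent set of $G$ has fewer than $\delta n$ vertices.
\end{itemize}
\end{theorem}

Together with the quasi-linear PCP of Bafna, Minzer, and Vyas \cite{BMV24}, this answers the question.

\begin{theorem}\label{thm:time}
For every $\delta>0$ and odd $g\geq3$, there is a polynomial-time reduction from 3SAT formulas of size $N$ to bounded-degree graphs $G$ with $n=\tO(N)$ vertices. If the formula is satisfiable, then $G\to C_g$. Otherwise $G$ has no independent set of size $\delta n$.

In particular, suppose that for some constants $Q$ and $0<\eps<1$, we can $Q$-color 3-colorable graphs in time $2^{O(n^{1-\eps})}$. Then 3SAT can be decided in time $2^{\tO(N^{1-\eps})}$.
\end{theorem}

We state this as an implication, and not under the Exponential Time Hypothesis, because a $2^{o(N)}$-time algorithm for 3SAT has been announced \cite{OAI26b}. Whatever the true complexity of 3SAT is, Theorem~\ref{thm:time} transfers it to coloring, up to logarithmic factors in the input size. It does the same for every promise problem ``$G\to H_1$ versus $G\not\to H_2$'' with $H_1$ non-bipartite and $H_2$ loopless, the family that Brakensiek and Guruswami \cite{BG21} conjectured to be NP-hard. Indeed, $H_1$ contains an odd cycle, and $G\to H_2$ gives an independent set of size $n/|V(H_2)|$.

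Our reduction is also local, so it gives an unconditional lower bound for the Lasserre hierarchy.

\begin{theorem}\label{thm:lasserre}
For every $\delta>0$ there is a $c>0$ and an infinite family of bounded-degree graphs with no independent set of size $\delta n$, for which the Lasserre relaxation of 3-coloring is feasible at degree $cn$.
\end{theorem}

The degree is optimal up to the constant, since degree $2n$ decides 3-colorability. Finally, the exponent of our reduction does not depend on $\delta$, so we can let $\delta$ tend to zero and stay in polynomial time. A growing number of colors is obtained in \cite{FMW26} by a superpolynomial reduction.

\begin{theorem}\label{thm:growing}
There is a computable function $Q(n)\to\infty$ such that it is NP-hard to distinguish 3-colorable graphs from graphs that are not $Q(n)$-colorable.
\end{theorem}

This function grows extremely slowly. Our results determine the time needed for a constant number of colors. They do not decide whether $n^{\eps}$ colors can be had in polynomial time, and the gap in Theorem~\ref{thm:lasserre} is not polynomial.

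\paragraph{Techniques}
Our reduction has the same outline as that of \cite{OAI26}. It works with a random chain of label sets, each projecting onto the one below. A vertex gives every label a phase on the circle, formed as a sum of random phases from several levels of the chain. An independent set yields short lists of labels. The argument needs that a list computed from the upper part of the chain and a list computed from the lower part do not collide \emph{even after both are projected to the bottom level}. This is more than the usual soundness of a layered PCP \cite{DGKR05}, which only says that labels at different levels are rarely consistent. Layered PCPs of quasi-linear size were recently given by Karthik and Minzer \cite{KM26}, with an application to hypergraph vertex cover.

In \cite{OAI26}, the stronger property comes from using an independent test for each level, and this is what costs a factor $M$ per level. We take the tests along a single random walk, and let the levels be \emph{nested balls} centered on the walk. The smallest ball still contains the whole walk, so a collision there solves a test on the walk. A ball is determined by its center, however, so it does not reveal which of its tests the walk used. Each level now costs only a constant factor. Labels that assign values to whole balls go back to Dinur's graph powering \cite{Din07}, where they serve to amplify a gap. We also replace the zero-length links of \cite{OAI26} by links of positive length. This bounds the degree and gives every edge a local justification, which we use for Theorem~\ref{thm:lasserre}.

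The rest of the soundness argument is due to \cite{OAI26}: the odd Lipschitz function, the lists obtained from juntas, the use of minimax and Ramsey's theorem to choose levels, the auxiliary shifts, and the geometrically distributed amplitudes. In Sections \ref{sec:levels} and~\ref{sec:sound} we prove in full the versions that we need.

\section{Preliminaries}\label{sec:prelim}

We write $[r]=\{1,\dots,r\}$, and $\tO(N)$ for $O(N\log^cN)$ with $c$ constant. The circle is $\T=\mathbb{R}/\mathbb{Z}$, and $|x|$ is the distance from $x\in\T$ to $0$. Products of intervals or circles carry the sup metric and the uniform measure.

\paragraph*{Label Cover}
An instance $\Psi$ has disjoint sets $U$ and $V$ of variables, with alphabets $\Sigma_U$ and $\Sigma_V$, and a non-empty set $E$ of $M$ \emph{tests}. A test $e$ has variables $u(e)\in U$ and $v(e)\in V$ and a map $\pi_e:\Sigma_U\to\Sigma_V$. An assignment $a$ satisfies $e$ if $\pi_e(a(u(e)))=a(v(e))$. The largest fraction of tests satisfied by one assignment is $\val(\Psi)$. We make no assumption on how many tests a variable is in.

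We use two PCP theorems. In both, a satisfiable formula is mapped to an instance of value $1$, and an unsatisfiable one to an instance of value at most $\sigma$.

\begin{theorem}[\cite{BMV24}]\label{thm:bmv}
For every constant $\sigma>0$, there is a polynomial-time reduction from 3SAT formulas of size $N$ to Label Cover with $\tO(N)$ tests and alphabets of constant size.
\end{theorem}

\begin{theorem}[\cite{MR10}]\label{thm:mr}
For every $\sigma>0$, which may depend on $N$, there is a reduction from 3SAT formulas of size $N$ to Label Cover with $N^{1+o(1)}\textnormal{poly}(1/\sigma)$ tests and alphabets of size $2^{\textnormal{poly}(1/\sigma)}$. Its running time is polynomial in $N$ and this bound on the alphabets.
\end{theorem}

\paragraph*{Expanders}
For every rational $\xi>0$ we can compute a degree $\Delta$ and then, for every $\ell\geq1$, build in polynomial time a $\Delta$-regular multigraph on $\ell$ vertices, with loops allowed, whose random walk matrix is symmetric and shrinks the Euclidean norm of every mean-zero vector by a factor $\xi$. We call it a \emph{$\xi$-expander}. It is obtained as a power of a standard expander with loops added \cite{HLW06,Din07}.

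\paragraph*{Lipschitz functions}
For a function $F$ on $[0,1]^X$ and $x\in X$, let $\Ex_xF$ be its average over coordinate $x$. The \emph{influence} $\Inf_x(F)=\|F-\Ex_xF\|_2$ is the $L^2$ distance from $F$ to the functions that do not depend on $x$. Part (b) below is Austin's continuous version \cite{Aus16} of Friedgut's junta theorem \cite{Fri98}. We include the proof since we want a computable bound.

\begin{lemma}\label{lem:junta}
There is a computable function $J(L,\gamma)\geq1$ such that the following hold for every finite $X$ and every $L$-Lipschitz $F:[0,1]^X\to[-1,1]$.
\begin{itemize}\packlist
\item[(a)] $\sum_x\Inf_x(F)^2\leq2L$.
\item[(b)] $F$ is within $L^2$ distance $\gamma$ of a function of at most $J(L,\gamma)$ coordinates.
\item[(c)] If $\Ex F=0$ and all influences are at most $\gamma/J(L,\gamma)$, then $\|F\|_2\leq2\gamma$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $o_x$ be the oscillation of $F$ along the line in direction $x$ through a random point. It is at most the integral of $|\partial_xF|$ on that line. Almost everywhere $\sum_x|\partial_xF|\leq L$, so $\sum_x\Ex\, o_x\leq L$. Since $|F-\Ex_xF|\leq\min\{2,o_x\}$, we get (a).

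For (b), choose $b$ with $L2^{-b}\leq\gamma/2$, and let $\Phi$ be the expectation of $F$ given the first $b$ binary digits of each coordinate. Then $\Phi$ is a function on a Boolean cube, and $|F-\Phi|\leq\gamma/2$. For a digit $i$ of coordinate $x$, let $\Phi_i=\Phi-\Ex_i\Phi$ and $w_i=\|\Phi_i\|_1$. We have $|\Phi_i|\leq1$ and $w_i\leq\Ex\, o_x$, so $\sum_i\|\Phi_i\|_2^2\leq\sum_iw_i\leq bL$. Hence $\Phi$ has Fourier weight at most $bL/k$ above degree $k$. By Bonami's inequality \cite{OD14}, the weight on sets of size at most $k$ containing $i$ is at most $3^k\|\Phi_i\|_{4/3}^2\leq3^kw_i^{3/2}$. Summed over the digits with $w_i<\tau$, this is at most $3^k\sqrt\tau\,bL$. Choose $k$ and then $\tau$ so that both bounds are at most $\gamma^2/8$. Then $\Phi$ is within $\gamma/2$ of a function of the remaining digits, and there are at most $bL/\tau$ of them.

For (c), let $S$ be the coordinates from (b), and let $F_S$ be the expectation of $F$ given them. Then $\|F-F_S\|_2\leq\gamma$. Averaging out the coordinates of $S$ one at a time gives $\|F_S-\Ex F\|_2\leq\sum_{x\in S}\Inf_x(F)\leq\gamma$.
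\end{proof}

\section{Introducing nested balls}\label{sec:balls}

This section contains the new ingredient. Let $\Psi$ have alphabets of size at most $K$. Fix a number $r$ of levels and a rational $\sigma>0$, and put $\xi=\sigma/(2K)$.

\paragraph{The test graph.}
For each variable, we put a $\xi$-expander of degree $\Delta$ on the set of tests that contain it, as in the usual degree reduction for PCPs \cite{Din07,MR10}. The union of these expanders is the \emph{test graph}. Its vertex set is $E$ and its degree is $2\Delta$.

\paragraph{Windows.}
For $e\in E$ and $0\leq j\leq r$, the \emph{window} $W(e,j)$ has \emph{center} $e$ and consists of the tests within distance $2r+2j$ of $e$ in the test graph. We regard windows with different $(e,j)$ as different, and write $W'\subseteq W$ if all tests of $W'$ are in $W$. A \emph{label} of $W$ is an assignment to the variables of its tests that satisfies all these tests. The set of labels is $\Lambda(W)$, and its size is bounded independently of $M$. If $W'\subseteq W$, then a label $a$ of $W$ restricts to a label $a|W'$ of $W'$. In this section we assume that every window has a label.

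\paragraph{Chains.}
Pick $e_r\in E$ uniformly. For $j=r,\dots,1$, let $f_j$ be a random neighbor of $e_j$ in the expander of $v(e_j)$, and let $e_{j-1}$ be a random neighbor of $f_j$ in the expander of $u(f_j)$. Thus
\begin{equation}\label{eq:step}
v(f_j)=v(e_j)\quad\textnormal{and}\quad u(f_j)=u(e_{j-1}).
\end{equation}
We call this walk a \emph{chain}, and put $W_j=W(e_j,j)$. There are $M\Delta^{2r}$ equally likely chains. Consecutive centers are at distance at most $2$, and the walk has length $2r$. Therefore
\begin{equation}\label{eq:nested}
W_0\subseteq W_1\subseteq\dots\subseteq W_r,\quad\textnormal{and $W_0$ contains every test of the walk.}
\end{equation}

\begin{lemma}\label{lem:chain}
Suppose $\val(\Psi)\leq\sigma$, and let $0\leq h<r$. Let $S^-$ be a list of at most $d$ labels of windows among $W_0,\dots,W_h$, determined by $e_0,\dots,e_h$. Let $S^+$ be a list of at most $d$ labels of windows among $W_{h+1},\dots,W_r$, determined by $e_{h+1},\dots,e_r$. The probability that some label in $S^-$ and some label in $S^+$ have the same restriction to $W_0$ is at most $2d^2\sigma$.
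\end{lemma}
\begin{proof}
By padding the lists and taking a union bound, it suffices to treat single labels $a^-$ and $a^+$. Write $e=e_{h+1}$, $f=f_{h+1}$, and $e'=e_h$, and put
\[x=a^-(u(e')),\qquad y=a^+(v(e)).\]
These values are defined by \req{eq:nested}. If $a^-|W_0=a^+|W_0$, then this common label satisfies $f$, so $\pi_f(x)=y$ by \req{eq:step}. We will bound the probability of this equation.

The value $x$ is determined by $e_0,\dots,e_h$, and $y$ by $e_{h+1},\dots,e_r$. The walk is a Markov chain. Hence, given $(e,f,e')$, the values $x$ and $y$ are independent, the law $\nu^-_{e'}$ of $x$ depends only on $e'$, and the law $\nu^+_e$ of $y$ depends only on $e$. The walk matrices are symmetric, so $f$ is uniform, and given $f$, the tests $e'$ and $e$ are independent random neighbors of $f$ in its two expanders. Thus $x$ and $y$ are independent given $f$, and their laws $\hat\nu^-_f$ and $\hat\nu^+_f$ are the averages of $\nu^-$ and $\nu^+$ over these neighbors.

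For $u\in U$, let $\bar\nu^-_u$ be the average of $\nu^-$ over all tests containing $u$. Define $\bar\nu^+_v$ for $v\in V$ in the same way. Applying expansion to each symbol of the alphabet, we get
\[\Ex_f\,\|\hat\nu^-_f-\bar\nu^-_{u(f)}\|_2^2\leq\xi^2\,\Ex_f\,\|\nu^-_f\|_2^2\leq\xi^2,\]
where the norms are those of vectors indexed by $\Sigma_U$. So the expected $\ell_1$ distance between $\hat\nu^-_f$ and $\bar\nu^-_{u(f)}$ is at most $\xi\sqrt K\leq\sigma/2$. The same holds for $\hat\nu^+_f$ and $\bar\nu^+_{v(f)}$.

If we draw $x$ from $\bar\nu^-_{u(f)}$ and $y$ from $\bar\nu^+_{v(f)}$ instead, the probability that $\pi_f(x)=y$ therefore changes by at most $\sigma$. It is now the expected fraction of tests satisfied by a random assignment, and so it is at most $\val(\Psi)\leq\sigma$.
\end{proof}

\section{Choosing the levels}\label{sec:levels}

A vertex of our graph will use $s$ of the $r$ levels. Here we choose their distribution. This section is purely combinatorial.

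A \emph{list family} assigns a set $A(I)$ of size at most $d$, from an arbitrary universe, to each $I\subseteq[r]$ with $|I|\leq s$, where $A(\emptyset)=\emptyset$. It is \emph{separated} if $A(I)\cap A(I')=\emptyset$ whenever $\max I<\min I'$. A set $B\subseteq[r]$ of size $s$ is \emph{clean} for the family if
\begin{equation}\label{eq:clean}
\bigcap_{h\in I}A(I\setminus\{h\})=\emptyset\quad\textnormal{for every non-empty $I\subseteq B$.}
\end{equation}
The next lemma is a weak form of the alignment lemma of \cite{OAI26}, and the proof follows the strategy used there.

\begin{lemma}\label{lem:levels}
Given $s\geq2$, $d$, and a rational $\eps>0$, we can compute an integer $r\geq s$ and a rational distribution $\mu$ on the $s$-subsets of $[r]$ such that, for every separated list family, $B\sim\mu$ is clean with probability at least $1-\eps$.
\end{lemma}
\begin{proof}
For non-empty $I$, pad $A(I)$ to size $d$ with new elements, and name its elements by the symbols $(I,1),\dots,(I,d)$. The \emph{pattern} of the family on a set $Z$ of levels records which of the symbols $(I,i)$ with $I\subseteq Z$ name the same element. Here we identify $Z$ with $\{1,\dots,|Z|\}$ in increasing order. There are finitely many patterns of each size, and the pattern on $[r]$ determines whether the family is separated and which sets are clean.

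For a given $r$, we can thus look for $\mu$ by solving a finite linear program. It is enough to show that this succeeds for some $r$. Suppose not. By the minimax theorem, for every $r\geq s$ there is then a random separated family for which each $s$-set is unclean with probability more than $\eps$.

\paragraph{Passing to a limit.}
Fix $\ell$. Color each subset of $[r]$ of size at most $\ell$ by the law of its pattern, with all probabilities rounded to multiples of $1/\ell$. For large $r$, Ramsey's theorem gives a set of $\ell$ levels in which subsets of equal size have equal colors. Let $\ell\to\infty$ along a subsequence on which these laws converge for every size. The limit laws are consistent under restriction to arbitrary subsets. By Kolmogorov's extension theorem, they define a random equivalence relation on the symbols $(I,i)$ with $I\subset\mathbb{Q}$ such that
\begin{itemize}\packlist
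\item the law of the pattern on a finite $Z\subset\mathbb{Q}$ depends only on $|Z|$;
\item almost surely, $(I,i)$ and $(I',i')$ are inequivalent whenever $\max I<\min I'$;
\item each $s$-set is unclean with probability at least $\eps$.
\end{itemize}
By the last property, there are $k\geq2$ and indices $i_1,\dots,i_k$ such that, for $I=\{b_1<\dots<b_k\}$, the event
\[\mathcal{E}(I):\quad\textnormal{the symbols $(I\setminus\{b_h\},i_h)$, $h=1,\dots,k$, are all equivalent}\]
has positive probability. For $(k-1)$-sets $Y$ and $Y'$, let $\kappa(Y,Y')$ be the probability that $(Y,i_1)$ and $(Y',i_1)$ are equivalent. It depends only on the relative order of the elements of $Y$ and $Y'$. We will show that $\kappa$ is positive for some disjoint pair, and also that it is zero for all disjoint pairs.

\paragraph{Some disjoint pair has $\kappa>0$.}
Consider sets $Z_1,\dots,Z_k$, each lying entirely below the next, and the event that $\mathcal{E}(I)$ holds for all their transversals $I$. It has positive probability when all $Z_h$ are singletons. Suppose it has probability $p>0$ and that $Z_h$ is a singleton. Take more than $1/p$ rationals between the neighboring sets as candidates for $Z_h$. Each gives an event of probability $p$, so two of these events intersect with positive probability. Thus we can replace $Z_h$ by a pair. Repeating this, we make all $Z_h$ pairs.

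On the resulting event, each transversal $I$ has an equivalence class given by $\mathcal{E}(I)$. This class contains $(I\setminus\{b_h\},i_h)$, so it does not change when we switch the $h$th element of $I$. It is therefore the same for all transversals. Take two disjoint transversals and delete the first element of each. This gives disjoint $Y,Y'$ with $\kappa(Y,Y')>0$.

\paragraph{Every disjoint pair has $\kappa=0$.}
The kernel $\kappa$ is an average of indicators of equivalence relations, so it is positive semi-definite. Write $\kappa(Y,Y')=\langle w_Y,w_{Y'}\rangle$ with unit vectors $w_Y$.

Let $Y,Y'$ be disjoint and let $y\in Y$. For $z$ in the same gap of $Y\setminus\{y\}$ as $y$, let $Y_z$ be $Y$ with $y$ replaced by $z$. For distinct $z,z'$ in this gap, $\langle w_{Y_z},w_{Y_{z'}}\rangle$ has a fixed value $\rho$. Let $y^*\notin Y'$ be another point in the gap. Take $\ell$ points $z$ close enough to $y$ that $\kappa(Y_z,Y')=\kappa(Y,Y')$, and $\ell$ other points close enough to $y^*$ that $\kappa(Y_z,Y')=\kappa(Y_{y^*},Y')$. The two averages of the vectors $w_{Y_z}$ have squared distance $2(1-\rho)/\ell$. Taking inner products with $w_{Y'}$ and letting $\ell\to\infty$, we get $\kappa(Y_{y^*},Y')=\kappa(Y,Y')$.

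We can therefore move the elements of $Y$ below $\min Y'$, smallest first, without changing $\kappa$. By separation, $\kappa$ is then zero. This contradiction proves the lemma.
\end{proof}

\section{The graph}\label{sec:graph}

We may assume that $\delta\leq1$ is rational. The parameters are chosen in the following order. First we set
\begin{equation}\label{eq:par1}
\eps=\frac{\delta}{16},\quad\eta=\frac1{2g},\quad L=\frac2\eta,\quad\beta=\frac{\eps}{J(L,\eps)},\quad m=\left\lceil\frac{4L}\beta\right\rceil,\quad\lambda=\frac{\eps\beta^2}{8L}.
\end{equation}
A random \emph{amplitude} takes the value $k\in\{0,\dots,m\}$ with probability $p_k$ proportional to $\lambda^k$. Next we choose an integer $s\geq2$, a rational $\gamma>0$, and $d$, with
\begin{equation}\label{eq:par2}
(1-p_m)^s\leq\eps,\qquad4s\gamma^2/\beta^2\leq\eps,\qquad d=m^sJ(sL,\gamma).
\end{equation}
Lemma \ref{lem:levels} gives $r$ and $\mu$. Finally,
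\begin{equation}\label{eq:par3}
\sigma=\frac{\eps}{2\cdot4^rd^2},\qquad P=2ms,\qquad D=mP,\qquad R=4r(D+1).
\end{equation}
All of these are computable from $\delta$ and $g$ alone. The alphabet size $K$ enters only through the expanders of Section~\ref{sec:balls}. From now on, ``constant'' means bounded by a computable function of $\delta$, $g$, and $K$.

We say that $\Psi$ is \emph{locally satisfiable} if, for every test $e$, some assignment satisfies all tests within distance $R$ of $e$. In that case every window has a label.

\paragraph{Points and links.}
A \emph{point} is a pair $x=(W,\varphi)$, where $W$ is a window and $\varphi:\Lambda(W)\to\T$ takes values that are multiples of $1/D$. Its \emph{antipode} is $\bar x=(W,\varphi+1/2)$, which is a point because $D$ is even. We put an undirected \emph{link} between $(W,\varphi)$ and $(W',\varphi')$ if $W'\subseteq W$ and
\[|\varphi(a)-\varphi'(a|W')|\leq1/D\quad\textnormal{for all $a\in\Lambda(W)$.}\]
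Each link has length $1/D$, and $\dist$ is the shortest-path distance, which may be infinite. Taking antipodes preserves $\dist$. Two points with the same window are at distance at most $\|\varphi-\varphi'\|_\infty$, since a link can move all phases at once.

The reduction is Algorithm \ref{alg:main}.

\begin{algorithm}[ht]
\caption{From Label Cover to a graph}\label{alg:main}
\lIf{$\Psi$ is not locally satisfiable}{\Return a clique on $\lfloor1/\delta\rfloor+1$ vertices}
\ForEach{chain, with windows $W_0\subseteq\dots\subseteq W_r$}{
create $C_0$ vertices, divided among the outcomes $(B,t,\theta)$ of the following experiment in proportion to their probabilities:\\
\quad draw $B\sim\mu$\;
\quad draw independent amplitudes $t_j$ for $j\in B$, and set $t_j\asgn0$ for $j\in[r]\setminus B$\;
\quad draw $\theta_j(a)\in\{0,1/P,\dots,(P-1)/P\}$ uniformly and independently for $j\in B$, $a\in\Lambda(W_j)$\;
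give each vertex the \emph{location} $(W_r,\varphi)$, where $\varphi(a)=\sum_{j\in B}(t_j/m)\,\theta_j(a|W_j)\bmod1$\;
}
join two distinct vertices if their locations $x,y$ satisfy $\dist(x,\bar y)\leq\eta$\;
\Return the resulting graph $G$\;
\end{algorithm}

\paragraph{Size and degree.}
The label sets have constant size, so the probabilities of the outcomes have a constant common denominator $C_0$. The graph has $C_0\Delta^{2r}M$ vertices, and a uniform vertex is distributed as a random chain with a random outcome.

The centers of two linked points are within distance $4r$ in the test graph, and a path of length at most $\eta$ has at most $D$ links. Hence
\begin{equation}\label{eq:local}
\begin{minipage}{0.85\textwidth}
on a path of length at most $\eta$ from $x$, all tests of all windows are within distance $R$ of the center of $x$.
\end{minipage}
\end{equation}
Each test is the center of a constant number of points and vertices. So $G$ has constant degree, and the neighbors of a vertex are found by a search of constant size. Local satisfiability is checked by brute force in each ball. The running time is a constant times a fixed polynomial in $M$.

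\paragraph{Coloring the graph.}
If an assignment $a$ satisfies the tests of $W$, then the point $x=(W,\varphi)$ has a \emph{phase} $x(a)=\varphi(a|W)$ and a \emph{color} $\lfloor g\cdot x(a)\rfloor\in\mathbb{Z}_g$. We view $C_g$ as the graph on $\mathbb{Z}_g$ in which two elements are adjacent if they differ by $(g\pm1)/2$.

\begin{lemma}\label{lem:complete}
Suppose $\dist(x,\bar y)\leq\eta$, and let $a$ satisfy all tests within distance $R$ of the center of $x$. Then the colors of $x$ and $y$ are adjacent in $C_g$.
\end{lemma}
\begin{proof}
By \req{eq:local}, all points on a shortest path from $x$ to $\bar y$ have a phase. It changes by at most $1/D$ along a link, so $|y(a)-x(a)-1/2|\leq\eta=1/(2g)$. Thus $g\cdot y(a)-g\cdot x(a)$ lies between the integers $(g-1)/2$ and $(g+1)/2$, modulo $g$. After rounding both terms down, the difference is one of these two integers.
\end{proof}

If $\val(\Psi)=1$, then $\Psi$ is locally satisfiable, and Lemma \ref{lem:complete} gives $G\to C_g$. Since $C_g$ has no loops, the lemma also shows that whenever $\Psi$ is locally satisfiable,
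\begin{equation}\label{eq:noloop}
\dist(x,\bar x)>\eta\quad\textnormal{for every point $x$.}
\end{equation}

\section{Analyzing independent sets}\label{sec:sound}

Suppose now that $\val(\Psi)\leq\sigma$. The clique in the first line of Algorithm~\ref{alg:main} has no independent set of density $\delta$, so we may assume that $\Psi$ is locally satisfiable. Fix a non-empty independent set of $G$, and let $X$ be its set of locations. By independence and \req{eq:noloop}, we have $\dist(\bar x,X)>\eta$ for all $x\in X$.

\paragraph{An odd Lipschitz function.}
For a point $x$, let $b(x)=\max\{0,\,1-\dist(x,X)/\eta\}$. This function is $(1/\eta)$-Lipschitz in the sup metric on the points of each window. We extend it to all $\varphi:\Lambda(W)\to\T$ by
\[b(W,\varphi)=\max\Big\{0,\ \max_{\textnormal{points }(W,\psi)}\big(b(W,\psi)-\|\varphi-\psi\|_\infty/\eta\big)\Big\},\]
and we set $F(W,\varphi)=b(W,\varphi)-b(W,\varphi+1/2)$. Then $F$ has values in $[-1,1]$, is $L$-Lipschitz in $\varphi$, changes sign when $1/2$ is added to $\varphi$, and equals $1$ on $X$.

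If $W'\subseteq W$, we regard a function $\varphi$ on $\Lambda(W')$ also as the function $a\mapsto\varphi(a|W')$ on $\Lambda(W)$. Then
\begin{equation}\label{eq:compat}
|F(W,\varphi)-F(W',\varphi)|\leq2L/D\leq L/m.
\end{equation}
Indeed, rounding $\varphi$ to multiples of $1/D$ changes each side by at most $L/(2D)$, and the two points obtained are linked.

\paragraph{The lists.}
Fix a chain. From now on, $\theta$ has independent coordinates $\theta_j(a)$ that are uniform in $[0,1]$. Let $t\in\{0,\dots,m\}^r$ have support $I$, with $1\leq|I|\leq s$. Put $W_I=W_{\max I}$ and
\[\varphi_{t,\theta}(a)=\sum_{j\in I}(t_j/m)\,\theta_j(a|W_j)\bmod1,\qquad F_t(\theta)=F(W_I,\varphi_{t,\theta}).\]
Then $F_t$ is an $sL$-Lipschitz function of the coordinates at the levels in $I$. By Lemma~\ref{lem:junta}(b), it is within $L^2$ distance $\gamma$ of a function $F^*_t$ of at most $J(sL,\gamma)$ of them. The function $F_t$ is determined by $t$ and the centers $e_j$ with $j\in I$, and we choose $F^*_t$ by a fixed rule from the same data.

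Each coordinate is indexed by a label. Let $S(I)$ be the set of labels that index a coordinate of some $F^*_t$ with support $I$. By \req{eq:par2}, we have $|S(I)|\leq d$. We define a list family by
\[A(I)=\{a|W_0\;:\;a\in S(I)\}.\]
We apply Lemma \ref{lem:chain}, with $h=\max I$, to each of the at most $4^r$ pairs with $\max I<\min I'$. By \req{eq:par3}, the family is separated with probability at least $1-\eps$ over the chain. The set $B$ is independent of the chain, so Lemma~\ref{lem:levels} gives
\begin{equation}\label{eq:unclean}
\Pr[\textnormal{$B$ is not clean}]\leq2\eps.
\end{equation}

Call $t$ \emph{full} if $t_j=m$ for some $j$. We now come to the key estimate.

\begin{lemma}\label{lem:key}
Fix a chain and a set $B$ that is clean for its list family. For random $t$ and $\theta$,
\[\Ex\big[F_t(\theta)^2\cdot\mathbf{1}[\textnormal{$t$ is full}]\big]\leq4\eps^2+2\eps.\]
\end{lemma}
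\begin{proof}
By \req{eq:clean}, for every non-empty $I\subseteq B$ we can fix a map $\hub_I:\Lambda(W_0)\to I$ such that
\begin{equation}\label{eq:hub}
\hub_I(a)=h\quad\Longrightarrow\quad a\notin A(I\setminus\{h\}).
\end{equation}
For a label $a$ of a higher window of the chain, let $\hub_I(a)=\hub_I(a|W_0)$. For $t\neq0$ with support $I$, we shift the phase of each label by an amount that depends on its hub:
\[H_{t,\theta}(z)=F\big(W_I,\ a\mapsto\varphi_{t,\theta}(a)+z_{\hub_I(a)}\big),\qquad z\in[0,1]^I.\]
This function is $L$-Lipschitz, with no dependence on $s$. It has mean zero, since adding $1/2$ to all $z_h$ modulo $1$ changes its sign.

Suppose $t$ is full, and let $j$ be the first level with $t_j=m$. Obtain $\theta^z$ from $\theta$ by adding $z_{\hub_I(a)}$ to $\theta_j(a)$ modulo $1$, for every $a\in\Lambda(W_j)$. Level $j$ has coefficient $1$, so
\begin{equation}\label{eq:absorb}
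H_{t,\theta}(z)=F_t(\theta^z),
\end{equation}
and $\theta^z$ is uniform for every fixed $z$. In particular $\Ex_\theta F_t(\theta)^2=\Ex_\theta\|H_{t,\theta}\|_2^2$. By Lemma~\ref{lem:junta}(c), we have $\|H_{t,\theta}\|_2^2\leq4\eps^2$ unless some $h\in I$ has influence at least $\beta$. Since $|H_{t,\theta}|\leq1$, it suffices to show that
\begin{equation}\label{eq:goal}
\sum_{h\in B}\Pr\big[\textnormal{$t$ is full},\ t_h\geq1,\ \Inf_h(H_{t,\theta})\geq\beta\big]\leq2\eps.
\end{equation}
We split the sum according to $t_h$. Let $t'$ denote $t$ with $t_h$ lowered by one.

\paragraph{The terms with $t_h\geq2$.}
Here $t'$ has the same support as $t$, and hence the same hubs. So $|H_{t,\theta}-H_{t',\theta}|\leq L/m\leq\beta/2$ everywhere, and influence at least $\beta$ for $t$ implies influence at least $\beta/2$ for $t'$. For fixed $h$, the map $t\mapsto t'$ is injective, and $t$ is exactly $\lambda$ times as likely as $t'$. These terms therefore sum to at most $\lambda$ times the expected number of coordinates of $H_{t,\theta}$ with influence at least $\beta/2$, counted as zero for $t=0$. By Lemma~\ref{lem:junta}(a), this number never exceeds $8L/\beta^2$. By \req{eq:par1}, the contribution is at most $\eps$.

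\paragraph{The terms with $t_h=1$.}
Fix $h$ and a full $t$ with $t_h=1$. Since $m\geq2$, we have $h\neq j$, and $t'$ has the non-empty support $I\setminus\{h\}$. By the Lipschitz bound and \req{eq:compat}, we have $|F_t-F_{t'}|\leq2L/m\leq\beta/2$ everywhere.

The coordinates of $\theta^z$ that depend on $z_h$ are indexed by labels with hub $h$. By \req{eq:hub}, none of these labels is in $S(I\setminus\{h\})$. Thus $F^*_{t'}(\theta^z)$ does not depend on $z_h$. Using \req{eq:absorb}, we get
\[\Inf_h(H_{t,\theta})\leq\beta/2+\Big(\Ex_z\big(F_{t'}(\theta^z)-F^*_{t'}(\theta^z)\big)^2\Big)^{1/2}.\]
The square of the last term has expectation at most $\gamma^2$ over $\theta$. By Markov's inequality, the influence reaches $\beta$ with probability at most $4\gamma^2/\beta^2$. By \req{eq:par2}, the sum over the $s$ levels $h$ is at most $\eps$. This proves \req{eq:goal}.
\end{proof}

\begin{proof}[ of Theorem \ref{thm:main}]
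Section \ref{sec:graph} gave the size, the degree, and the case $\val(\Psi)=1$. It remains to bound the density of our independent set, which is at most the probability that a random vertex is located in $X$.

We sample the location by rounding the continuous $\theta$ down to multiples of $1/P$. This changes each phase by at most $s/P=1/(2m)$. If $t$ is full and the location is in $X$, then by \req{eq:compat},
\[F_t(\theta)\geq1-L/m-L/(2m)\geq1/2.\]
By \req{eq:par2}, $t$ fails to be full with probability at most $\eps$. Together with \req{eq:unclean} and Lemma~\ref{lem:key}, this bounds the density by
\[\eps+2\eps+4(4\eps^2+2\eps)\leq12\eps<\delta.\]
\end{proof}

\section{Lower bounds for coloring}

\begin{proof}[ of Theorem \ref{thm:time}]
Take $\sigma$ from Theorem \ref{thm:main}. Apply Theorem~\ref{thm:bmv} with this $\sigma$, and then apply Theorem~\ref{thm:main} to the instance obtained. For the last statement, use $\delta=1/Q$ and $g=3$. We run the coloring algorithm on $G$ for its allotted time, and accept if it returns a proper $Q$-coloring. It does so if the formula is satisfiable. Otherwise no such coloring exists.
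\end{proof}

\begin{proof}[ of Theorem \ref{thm:growing}]
Given $Q\geq3$, we can compute $\sigma$ for $\delta=1/Q$ and $g=3$, then the alphabet bound $K$ of Theorem~\ref{thm:mr}, and then all constants of our reduction, including those in its size and running time. Do this for $Q=3,4,\dots$ in turn, writing $\lceil1/\sigma\rceil$, $K$, and the constants in unary, and stop after $\log N$ steps. Let $Q_0(N)$ be the last value completed. This function is non-decreasing and unbounded.

Theorems \ref{thm:mr} and \ref{thm:main} with $\delta=1/Q_0(N)$ now give a polynomial-time reduction, and for large $N$ the graph has $n\leq N^2$ vertices. It is either 3-colorable or not $Q_0(N)$-colorable. So we can take $Q(n)=Q_0(\lfloor\sqrt n\rfloor)$, with $Q(n)=3$ where this is undefined.
\end{proof}

\paragraph{The Lasserre hierarchy.}
Consider a system of constraints on variables with a finite domain. A \emph{$k$-junta} is a real function of at most $k$ of the variables. The Lasserre relaxation is \emph{feasible at degree $k$} if there is a linear functional $\pE$ on the span of the $k$-juntas such that
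\begin{itemize}\packlist
\item $\pE\,1=1$, and $\pE\,p^2\geq0$ for every $p$ in the span of the $\lfloor k/2\rfloor$-juntas;
\item for each constraint, $\pE\,p=0$ for every $k$-junta $p$ that is zero wherever this constraint holds.
\end{itemize}
For 3-coloring, the variables are the colors of the vertices and the constraints are the edges.

Let $q\geq3$ be a prime, and take $N$ variables over $\mathbb{F}_q$. A \emph{random line constraint} picks distinct variables $(x_i)_{i\in\mathbb{F}_q}$ and shifts $b_i\in\mathbb{F}_q$ uniformly. It requires that $i\mapsto x_i+b_i$ be an affine function on $\mathbb{F}_q$. The affine functions form a linear code with pairwise independent coordinates, so the following is a case of Tulsiani's extension of Schoenebeck's lower bound.

\begin{theorem}[\cite{Sch08,Tul09}; see also \cite{KMOW17}]\label{thm:random}
For every prime $q\geq3$ and integer $c_1\geq1$ there is a $c_2>0$ such that, for large $N$, with probability at least $1/2$, the Lasserre relaxation of $c_1N$ independent random line constraints is feasible at degree $c_2N$.
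\end{theorem}

\begin{proof}[ of Theorem \ref{thm:lasserre}]
Take $\sigma$ from Theorem \ref{thm:main} with $g=3$. We turn a system of line constraints into a Label Cover instance $\Psi$. The set $V$ consists of the $N$ variables. The set $U$ consists of the constraints, and its alphabet is the set of $q^2$ affine functions. For each constraint and each $i$, a test checks that the chosen function has value $x_i+b_i$ at $i$. Thus $M=qc_1N$.

We first choose $q$ and $c_1$ so that the value is small. Fix an assignment to $V$. The words $(x_i+b_i)_i$ of the constraints are then independent and uniform. Such a word agrees with some affine function in $\ell$ or more places with probability at most $q^2\binom q\ell q^{-\ell}\leq q^2/\ell!$. Taking $\ell=\lceil\sqrt q\,\rceil$, we see that for large $q$, the best fraction of agreement has expectation at most $\sigma/2$. By Hoeffding's inequality, its average over the constraints exceeds $\sigma$ with probability at most $\exp(-c_1N\sigma^2/2)$. For large $c_1$ this is below $q^{-N}/4$. A union bound and Theorem~\ref{thm:random} give, for every large $N$, a system with $\val(\Psi)\leq\sigma$ that has a functional $\pE$ of degree $k=\lfloor c_2N\rfloor$.

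We will use the following observation. Suppose a $(k-wq)$-junta $p$ is zero wherever $w$ given constraints all hold. Then $\pE\,p=0$, because splitting $p$ according to the first violated constraint writes it as a sum of $k$-juntas on which $\pE$ vanishes. With $p=1$, this shows that any constant number of constraints can be satisfied together. So $\Psi$ is locally satisfiable, and Algorithm~\ref{alg:main} returns a bounded-degree graph $G$ with $n=\Theta(N)$ vertices and no independent set of size $\delta n$.

An assignment to $V$ gives an affine function to each constraint that it satisfies. If it satisfies all constraints that occur in the window of a vertex of $G$, we give the vertex its color from Section~\ref{sec:graph}. Otherwise we give it color $0$. There is a constant $w$ such that each color depends on at most $w$ variables. By Lemma~\ref{lem:complete}, we can choose $w$ so that, in addition, each edge is properly colored whenever a certain set of at most $w$ constraints holds.

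Given a function of the colors, we substitute these definitions and apply $\pE$. With $k'=\lfloor k/(2w)\rfloor$, a $k'$-junta in the colors becomes a $\lfloor k/2\rfloor$-junta in the variables. So the new functional is defined at degree $k'$, maps $1$ to $1$, and is non-negative on squares. For large $N$ we have $k/2\leq k-wq$, so by the observation it vanishes on every $k'$-junta that is zero wherever a given edge is properly colored. Thus the relaxation of 3-coloring $G$ is feasible at degree $k'=\Omega(n)$.
\end{proof}

\end{document}
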